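\documentclass{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[left=3cm, right=3cm, top=1.0in, bottom=1.0in]{geometry}

\title{A Global Lewy Theorem for Minimal Hypersurfaces and Harmonic Functions in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\keywords}[1]{\par\quad\textbf{Keywords:} #1}
\newcommand{\R}{\mathbb R}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\maketitle

\begin{abstract}
We prove that the catenoid is the only complete minimal hypersurface in $\R^4$ whose Gauss map is locally injective, and that an entire harmonic function on $\R^3$ with locally injective gradient is a quadratic polynomial. No growth, properness or topological assumption is made. Both results rest on a sharp differential inequality for the middle eigenvalue of the second fundamental form or of the Hessian. The first also needs the endpoint form of the stable Bernstein theorem, which we prove: a complete two-sided $\frac13$-stable minimal hypersurface in $\R^4$ is a hyperplane or a catenoid. We also classify the closed minimal hypersurfaces of $S^4$ with nowhere vanishing Gauss--Kronecker curvature.
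\end{abstract}

\keywords{Lewy theorem; gradient map; Gauss--Kronecker curvature; catenoid; stable Bernstein problem.}

\section{Introduction}

A solution of an elliptic equation comes with a natural map: its gradient or, for a minimal hypersurface, its Gauss map. The Jacobian of this map is the Hessian determinant or the Gauss--Kronecker curvature. In two dimensions there are many global solutions for which the map is locally one-to-one, such as the harmonic function $\operatorname{Re}e^z$, the helicoid and Enneper's surface. In three dimensions the same condition is much more restrictive.

Lewy \cite{Lewy} discovered that the Hessian determinant of a harmonic function of three variables changes sign near each of its zeros, unless it vanishes identically. A locally injective harmonic gradient in $\R^3$ is therefore a local diffeomorphism. Gleason and Wolff \cite{GW} extended the principle to $\R^n$ for Hessians with at most one negative eigenvalue. They also showed that in $\R^3$ the function $\log|\det D^2u|$ is superharmonic where it is finite.

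Nonlinear versions are recent. Li, Liu and Ma \cite{LLM} proved one for $p$-harmonic functions in $\R^3$ without critical points. Liu and Shi \cite{LS} treated every smooth elliptic equation $a^{ij}(Du)u_{ij}=0$ in three variables, including the minimal surface equation. These Lewy theorems describe a locally injective gradient near a point. They do not tell us which global solutions have such a gradient.

We answer this question for the minimal surface equation and for the Laplace equation. For a two-sided hypersurface with unit normal $\nu$, we write $A$ for the second fundamental form and $K=\det A$ for the Gauss--Kronecker curvature. A \emph{catenoid} in $\R^4$ is a complete non-flat minimal hypersurface of revolution. It is unique up to similarity, embedded and diffeomorphic to $\R\times S^2$. Its principal curvatures are $\lambda,\lambda,-2\lambda$ with $\lambda\ne0$.

\begin{theorem}\label{thm:main}
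Let $X:M^3\to\R^4$ be a complete, connected, two-sided minimal immersion. The following are equivalent.
\begin{enumerate}
\item[(a)] The Gauss map $\nu:M\to S^3$ is locally injective.
\item[(b)] $K$ does not change sign and is not identically zero.
\item[(c)] $X$ is an embedding onto a catenoid.
\end{enumerate}
\end{theorem}

Since $\Ric=-A^2$, the catenoid is thus the only complete minimal hypersurface in $\R^4$ with negative Ricci curvature. It is also the only one foliated by transversal hyperplane sections of positive curvature, because such sections force $A$ to have two eigenvalues of the same sign. Earlier characterizations assume two regular ends (Schoen \cite{Schoen}) or a foliation by round spheres (Jagy \cite{Jagy}).

For harmonic functions we obtain a Liouville theorem without a growth condition.

\begin{theorem}\label{thm:harm}
Let $u$ be harmonic on $\R^3$. Suppose that $Du$ is locally injective or, more generally, that $\det D^2u$ does not change sign and is not identically zero. Then $u$ is a quadratic polynomial.
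\end{theorem}

The dimension matters. The theorem fails in $\R^2$, as noted above. It fails in $\R^4=\mathbb C^2$, where the gradient of $\operatorname{Re}(z_1z_2+z_1^3)$ is a nonlinear diffeomorphism.

Theorem \ref{thm:main} is proved through a connection with stability. A two-sided minimal hypersurface in $\R^4$ is \emph{$\delta$-stable} if
\begin{equation}\label{eq:stable}
\delta\int_M|A|^2\eta^2\le\int_M|\nabla\eta|^2\qquad\text{for all }\eta\in C_c^\infty(M).
\end{equation}
We show that (b) forces $\frac13$-stability, and then we prove the following.

\begin{theorem}\label{thm:stable}
A complete, connected, two-sided, $\frac13$-stable minimal immersion $M^3\to\R^4$ is an embedding onto a hyperplane or a catenoid. If it is $\delta$-stable for some $\delta>\frac13$, it is a hyperplane.
\end{theorem}

The case $\delta=1$ is the stable Bernstein theorem of Chodosh and Li \cite{CL1}. The constant $\frac13$ is optimal for flatness, since the catenoid is $\frac13$-stable (Tam--Zhou \cite{TZ}). For $\delta>\frac13$, Bernstein theorems for proper immersions were obtained by Hong--Li--Wang \cite{HLW} and by Catino--Mari--Mastrolia--Roncoroni \cite{CMMR}, and Euclidean volume growth was proved by Cheng--Wei \cite{CW}. At $\delta=\frac13$ it is shown in \cite{CMMR}, following Cheng--Zhou \cite{ChZ}, that $M$ has one end or is a catenoid. To our knowledge the one-ended case at $\delta=\frac13$ was open, and Theorem \ref{thm:main} needs exactly this value.

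The eigenvalue inequality holds in every dimension. On closed hypersurfaces it gives rigidity directly.

\begin{theorem}\label{thm:sphere}
Let $M^n$, $n\ge3$, be a closed, connected, two-sided minimal hypersurface immersed in $S^{n+1}$, with $n-1$ positive principal curvatures at every point. Then these $n-1$ curvatures coincide, so $M$ covers one of Otsuki's hypersurfaces of revolution. If $M$ is embedded, it is the Clifford hypersurface $S^1(\sqrt{1/n})\times S^{n-1}(\sqrt{(n-1)/n})$. For $n=3$ it suffices to assume that $K$ does not change sign and is not identically zero.
\end{theorem}

There are two new ingredients. The first is that, when $A$ has $n-1$ positive eigenvalues, the power $\lambda_1^{(n-2)/n}$ of the smallest of them is a \emph{super}solution of $\Delta+\frac{n-2}n|A|^2$. This is opposite to the classical subsolution property of $|A|^{(n-2)/n}$. The second concerns the $\mu$-bubbles that Chodosh and Li \cite{CL2} construct in the Gulliver--Lawson conformal metric. Their area bounds the extrinsic density directly, and at $\delta=\frac13$ the bound is $\frac85$. Since this is less than $2$, multiple sheets cannot occur at infinity. We do not address the global problem for $p$-harmonic functions with $p\neq2$.

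Section 2 fixes a common setting for the three equations. Section 3 proves the eigenvalue inequalities, and Section 4 uses them to exclude zeros of $K$. Sections 5 and 6 treat $\frac13$-stable hypersurfaces with several ends and with one end. Sections 7 and 8 deal with harmonic functions and with the sphere. The proofs of Theorems \ref{thm:main} and \ref{thm:stable} are completed in Section 9.

\section{Preliminaries and Basic Identities}

We consider a symmetric tensor $A$ on a connected $n$-manifold $M$, $n\ge3$, in one of three situations:
\begin{itemize}
\item $M\subset\R^n$ is open, $A=D^2u$ with $u$ harmonic, and $V=0$;
\item $M$ is minimal in $\R^{n+1}$, $A$ is its second fundamental form, and $V=|A|^2$;
\item $M$ is minimal in $S^{n+1}$, $A$ is its second fundamental form, and $V=|A|^2-n$.
\end{itemize}
In each case the metric and $A$ are real analytic, and $A$ is trace-free. The tensor $T_{ijk}=\nabla_kA_{ij}$ is totally symmetric and trace-free, and
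\begin{equation}\label{eq:simons}
\Delta A+VA=0 .
\end{equation}
For hypersurfaces these are the Codazzi equation and Simons' identity \cite{Simons}. We always write $K=\det A$.

Let $M_0$ be the open set on which $A$ has the largest number of distinct eigenvalues. Its complement is a proper analytic subset, so it has measure zero. On $M_0$ the eigenvalues and eigenspaces are smooth. We compute in an orthonormal eigenbasis $e_1,\dots,e_n$ with eigenvalues $\lambda_1,\dots,\lambda_n$, and write $\partial_k$ for the derivative along $e_k$.

\begin{lemma}\label{lem:eig}
On $M_0$ we have $T_{ijk}=\delta_{ij}\partial_k\lambda_i$ whenever $\lambda_j=\lambda_i$, and
\begin{equation}\label{eq:eig}
\Delta\lambda_i+V\lambda_i=2\sum_{j:\,\lambda_j\ne\lambda_i}\ \sum_k\frac{T_{ijk}^2}{\lambda_i-\lambda_j}.
\end{equation}
Formula \eqref{eq:eig} also holds wherever $\lambda_i$ is simple.
\end{lemma}

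\begin{proof}
Extend $e_i$ to a local unit eigenvector field and differentiate $Ae_i=\lambda_ie_i$. This gives the first assertion, and also $\langle\nabla_ke_i,e_j\rangle=T_{ijk}/(\lambda_i-\lambda_j)$ for $\lambda_j\ne\lambda_i$. Differentiating $\partial_k\lambda_i=(\nabla_kA)(e_i,e_i)$ gives
\[
\Delta\lambda_i=(\Delta A)(e_i,e_i)+2\sum_k(\nabla_kA)(e_i,\nabla_ke_i).
\]
Now use \eqref{eq:simons}.
\end{proof}

\begin{lemma}\label{lem:zero}
If $n=3$ and $A\not\equiv0$, then $Z=\{A=0\}$ has zero capacity.
\end{lemma}

\begin{proof}
The analytic set $Z$ is a locally finite union of analytic submanifolds. Suppose that one of them is a surface $S$. Along $S$, a component of $T$ vanishes if one of its indices is tangential. The purely normal component then vanishes too, since $T$ is trace-free. So $A$ solves \eqref{eq:simons} with zero Cauchy data on $S$, and $A\equiv0$ by analyticity. Hence $Z$ consists of curves and points.
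\end{proof}

We shall use the following known facts.

\begin{lemma}[see {\cite[Lemma 2.2]{LLM}}]\label{lem:sign}
The Jacobian of a locally injective analytic map between connected oriented $3$-manifolds does not change sign and is not identically zero.
\end{lemma}

\begin{theorem}[Otsuki \cite{Otsuki}, do Carmo--Dajczer \cite{dCD}]\label{thm:rot}
Let $n\ge3$. A connected minimal hypersurface of $\R^{n+1}$ or $S^{n+1}$ which has a non-zero principal curvature of multiplicity $n-1$ at every point lies in a hypersurface of revolution. In $\R^4$ it lies in a catenoid.
\end{theorem}

\begin{lemma}[Fischer-Colbrie--Schoen \cite{FCS}]\label{lem:FCS}
A complete two-sided minimal hypersurface in $\R^4$ is $\frac13$-stable if and only if there is a smooth function $w>0$ with
\begin{equation}\label{eq:w}
\Delta w+\tfrac13|A|^2w=0 .
\end{equation}
\end{lemma}

\section{The eigenvalue inequalities}

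In this section we assume that the eigenvalues satisfy
\begin{equation}\label{eq:lor}
\lambda_n=-\mu<0<\lambda_1\le\dots\le\lambda_{n-1}
\end{equation}
throughout $M$. Thus $\mu=\lambda_1+\dots+\lambda_{n-1}\ge(n-1)\lambda_1$. The eigenvalue $-\mu$ is simple, hence smooth. The function $\lambda_1$ is the minimum of $A(v,v)$ over the unit vectors of the smooth bundle $e_n^\perp$, hence it is locally semiconcave. Put
\[
\theta=\frac{n-2}{n},\qquad \varphi=\lambda_1^\theta,\qquad \psi=\mu^\theta .
\]

\begin{proposition}\label{prop:key}
Under \eqref{eq:lor} we have, on $M_0$,
\begin{align}
\Delta\lambda_1+V\lambda_1&\le\frac{2(\partial_1\lambda_1)^2}{n\lambda_1}+\frac{2(\partial_n\lambda_1)^2}{\mu+\lambda_1}\le\frac2n\frac{|\nabla\lambda_1|^2}{\lambda_1},\label{eq:lam}\\
\Delta\mu+V\mu&\ge\frac{2(\partial_n\mu)^2}{n\mu}+\sum_{j<n}\frac{2(\partial_j\mu)^2}{\mu+\lambda_j}\ge\frac2n\frac{|\nabla\mu|^2}{\mu}.\label{eq:mu}
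\end{align}
Consequently, in the sense of distributions on $M$,
\begin{equation}\label{eq:supersub}
\Delta\varphi+\theta V\varphi\le0\le\Delta\psi+\theta V\psi .
\end{equation}
\end{proposition}

\begin{proof}
Let $J=\{j<n:\lambda_j>\lambda_1\}$. By Lemma \ref{lem:eig}, $T_{1jk}=0$ for all $k$ when $1<j<n$ and $j\notin J$. Moreover
\[
\Delta\lambda_1+V\lambda_1=\frac{2}{\mu+\lambda_1}\sum_kT_{1nk}^2-2\sum_{j\in J}\sum_k\frac{T_{1jk}^2}{\lambda_j-\lambda_1}.
\]
For $j\in J$ we have $\lambda_j-\lambda_1<\mu+\lambda_1$. So the term $T_{1nj}^2$ of the first sum is absorbed by the term $T_{1jn}^2$ of the second. Since $T_{1n1}=\partial_n\lambda_1$, we are left with
\[
\Delta\lambda_1+V\lambda_1\le\frac{2(\partial_n\lambda_1)^2+2T_{1nn}^2}{\mu+\lambda_1}-2\sum_{j\in J}\frac{T_{1jj}^2}{\lambda_j-\lambda_1}.
\]
Because $T$ and $A$ are trace-free,
\[
-T_{1nn}=\partial_1\lambda_1+\sum_{j\in J}T_{1jj},\qquad
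\mu+\lambda_1=n\lambda_1+\sum_{j\in J}(\lambda_j-\lambda_1).
\]
The Cauchy--Schwarz inequality therefore gives
\[
\frac{T_{1nn}^2}{\mu+\lambda_1}\le\frac{(\partial_1\lambda_1)^2}{n\lambda_1}+\sum_{j\in J}\frac{T_{1jj}^2}{\lambda_j-\lambda_1}.
\]
This proves \eqref{eq:lam}, as $\mu+\lambda_1\ge n\lambda_1$.

Next, \eqref{eq:eig} with $i=n$ reads
\begin{equation}\label{eq:muexact}
\Delta\mu+V\mu=2\sum_{j<n}\sum_k\frac{T_{njk}^2}{\mu+\lambda_j}\ge2\sum_{j<n}\frac{(\partial_j\mu)^2+T_{njj}^2}{\mu+\lambda_j}.
\end{equation}
Here $\sum_{j<n}T_{njj}=\partial_n\mu$ and $\sum_{j<n}(\mu+\lambda_j)=n\mu$. Cauchy--Schwarz yields \eqref{eq:mu}.

Since $1-\theta=2/n$, the inequalities \eqref{eq:supersub} hold pointwise on $M_0$, hence almost everywhere. The function $\psi$ is smooth. The function $\varphi$ is locally semiconcave, so the singular part of the measure $\Delta\varphi$ is non-positive. Thus \eqref{eq:supersub} holds in distributions.
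\end{proof}

The inequality for $\psi$ is a variant of the refined Kato inequalities in \cite{CZ,SSY,TZ}. The inequality for $\varphi$ is sharp: equality holds on the catenoid, and for the Newton potential, where $\varphi=c|x|^{2-n}$.

\section{The degenerate case}

We now show that in dimension three a weak sign of $K$ already gives \eqref{eq:lor}. For harmonic functions this is Lewy's theorem \cite{Lewy}. For minimal graphs with locally injective gradient it is contained in \cite{LS}. Proposition \ref{prop:key} gives a short proof for all three settings.

\begin{proposition}\label{prop:local}
Let $n=3$. If $K$ does not change sign and $K\not\equiv0$, then $K$ has no zeros, and one of $\pm A$ satisfies \eqref{eq:lor}.
\end{proposition}

\begin{proof}
Replacing $A$ by $-A$ if necessary, assume $K\le0$. Since $A$ is trace-free, its eigenvalues on $M\setminus Z$ are $-\mu<0\le\lambda_1\le\lambda_2$.

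Suppose that $\lambda_1=0$ at a point of $M\setminus Z$. Near that point all eigenvalues are simple. Using \eqref{eq:eig}, $\lambda_2-\lambda_1\le\mu+\lambda_1$ and $T_{133}=-T_{122}-\partial_1\lambda_1$, we get
\[
\Delta\lambda_1+V\lambda_1\le\frac{2(T_{113}^2+T_{133}^2-T_{122}^2)}{\mu+\lambda_1}
=\frac{2(\partial_3\lambda_1)^2+2\partial_1\lambda_1(\partial_1\lambda_1+2T_{122})}{\mu+\lambda_1}\le C|\nabla\lambda_1| .
\]
By the strong maximum principle $\lambda_1$ vanishes near the point. Then $K\equiv0$ by analyticity, a contradiction. Hence \eqref{eq:lor} holds on $M\setminus Z$.

The function $\varphi=\lambda_1^{1/3}$ is continuous on $M$ and vanishes exactly on $Z$. By Proposition \ref{prop:key} it is a supersolution of $\Delta+\frac13V$ on $M\setminus Z$. Sets of zero capacity are removable for bounded supersolutions. So by Lemma \ref{lem:zero}, $\varphi$ is a non-negative supersolution on all of $M$. The strong maximum principle shows that $Z$ is empty.
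\end{proof}

\section{The case of several ends}

In this section and the next, $X:(M^3,g)\to\R^4$ is a complete, connected, two-sided minimal immersion, and $w>0$ solves \eqref{eq:w}. The following result is due to Catino, Mari, Mastrolia and Roncoroni \cite{CMMR}. For completeness we give a proof, which is a Cheeger--Gromoll argument in a conformal metric as in \cite{CMMR}.

\begin{proposition}\label{prop:two}
If $M$ has at least two ends, then $X$ is an embedding onto a catenoid.
\end{proposition}

\begin{proof}
Let $b$ be a smooth function on an open set with $|\nabla b|=w^2$. Put $\tau=\nabla b/w^2$ and $y=\Delta b/w^2$. Since $\nabla^2b(\tau,\cdot)=d(w^2)$,
\[
|\nabla^2b|^2\ge|\nabla w^2|^2+\tfrac12(\Delta b-\partial_\tau w^2)^2+|\nabla^\perp w^2|^2
\ge\tfrac32|\nabla w^2|^2-\Delta b\,\partial_\tau w^2+\tfrac12(\Delta b)^2,
\]
where $\nabla^\perp$ is the component orthogonal to $\tau$. By \eqref{eq:w}, $\frac12\Delta w^4=\frac32|\nabla w^2|^2-\frac23|A|^2w^4$. Also $\Ric(\tau,\tau)=-|A\tau|^2$. Bochner's formula therefore gives
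\begin{equation}\label{eq:riccati}
\partial_\tau y+\tfrac12y^2\le|A\tau|^2-\tfrac23|A|^2\le0 .
\end{equation}
The last inequality holds because $A$ is trace-free. Equality in it forces the eigenvalues to be of the form $\lambda,\lambda,-2\lambda$.

Let $B_i$ be the $g$-ball of radius $i$ about a fixed point. Choose smooth $w_i>0$, equal to $w$ on $B_i$ and to $1$ outside a compact set. Let $d_i$ be the distance function of the complete metric $w_i^4g$. Fix a compact set $Q$ whose complement has two unbounded components, and choose $p_i^+,p_i^-\notin B_i$, one in each of them. A $d_i$-minimizing geodesic from $p_i^+$ to $p_i^-$ meets $Q$ at a point $z_i$. Set
\[
b_i^\pm=d_i(\cdot,p_i^\pm)-d_i(z_i,p_i^\pm).
\]
Then $b_i^++b_i^-\ge0$, with equality at $z_i$.

For $x\in B_{i/4}$, follow a $d_i$-minimizing geodesic from $x$ to $p_i^\pm$ for $g$-length $i/2$, arriving at a point $q$. This arc lies in $B_i$. The function $b=d_i(\cdot,q)$ is smooth along the arc except at $q$. Up to a constant, it touches $b_i^\pm$ from above at $x$. Integrating \eqref{eq:riccati} from $q$ to $x$ gives $y(x)\le4/i$. Hence $\Delta b_i^\pm\le4w^2/i$ on $B_{i/4}$ in the barrier sense.

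The functions $b_i^\pm$ are uniformly Lipschitz on compact sets. A subsequence converges locally uniformly to superharmonic functions $b^\pm$, whose sum is non-negative and vanishes somewhere. Thus $b^++b^-\equiv0$, and $b^+$ is harmonic. The eikonal equation $|\nabla b_i^+|=w^2$ passes to the limit in the viscosity sense. So \eqref{eq:riccati} applies to $b^+$, with $y=0$, and the eigenvalues of $A$ are $\lambda,\lambda,-2\lambda$ everywhere.

Since $M$ has two ends, $A\not\equiv0$. By Theorem \ref{thm:rot} and analyticity, $X(M)$ lies in a catenoid. As $M$ is complete, $X$ is a covering map onto it. The catenoid is simply connected, so $X$ is an embedding.
\end{proof}

\section{The case of one end}

Throughout this section $M$ is moreover simply connected and has one end. Fix $o\in\R^4\setminus X(M)$ and put $r=|X-o|$. We first follow the $\mu$-bubble argument of Chodosh--Li \cite{CL2}, with a weight adapted to $\delta=\frac13$.

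\begin{lemma}\label{lem:bubble}
For every compact connected $Q\subset M$ and every $\varepsilon\in(0,\frac58)$, there is a compact smooth domain $D\supset Q$ with
\[
\int_{\partial D}r^{-2}\,d\sigma\le\frac{4\pi}{5/8-\varepsilon}.
\]
\end{lemma}

\begin{proof}
The metric $\tilde g=r^{-2}g$ is complete, because $|\nabla r|\le1$. Since $\Delta r^2=6$ and $R_g=-|A|^2$, its scalar curvature is
\[
\tilde R=-r^2|A|^2+S,\qquad S=12-10|\nabla r|^2\ge2 .
\]
Put $U=r^{1/2}w$. Covariance of the conformal Laplacian and \eqref{eq:w} give
\[
(-8\tilde\Delta+\tilde R)U=r^{5/2}(-8\Delta+R_g)w=\tfrac53r^2|A|^2U .
\]
Hence $-\tilde\Delta U/U=\frac13r^2|A|^2-\frac18S$, and
\begin{equation}\label{eq:psc}
\frac{\tilde R}2-\frac32\frac{\tilde\Delta U}{U}=\frac5{16}S\ge\frac58 .
\end{equation}
For the rest of the proof all geometric quantities refer to $\tilde g$, and we omit the tildes.

Choose a smooth proper function $\rho\ge0$ with $|\nabla\rho|\le2$. Choose regular values $a<a+L$ of $\rho$ with $Q\subset\{\rho<a\}$ and $2\pi/L\le\frac35\varepsilon$. On $N=\{a<\rho<a+L\}$ define $h=\varepsilon\cot(\pi(\rho-a)/L)$. Then
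\begin{equation}\label{eq:h}
|\nabla h|\le\frac{2\pi}L\Big(\varepsilon+\frac{h^2}\varepsilon\Big)\le\varepsilon+\frac35h^2 .
\end{equation}
Let $f=\frac32\log U$, and let $\Omega_*=\{\rho<a'\}$ for a regular value $a'\in(a,a+L)$. Consider
\[
\int_{\partial^*\Omega}e^f-\int_N(\chi_\Omega-\chi_{\Omega_*})\,h\,e^f
\]
among sets $\Omega$ of finite perimeter with $\Omega\triangle\Omega_*\Subset N$. The function $h$ tends to $+\infty$ on the inner boundary of $N$ and to $-\infty$ on the outer boundary. By the existence theorem for warped $\mu$-bubbles \cite{Gromov,Zhu,CL3}, the functional has a minimizer $\Omega$ with smooth compact boundary in $N$.

Let $\Sigma$ be a component of $\partial\Omega$. Denote by $\mathbf n$ its outer normal, by $B$ its second fundamental form, by $H$ its mean curvature and by $K_\Sigma$ its Gauss curvature. Put $z=\partial_{\mathbf n}f$. The first variation gives $H=h-z$. The second variation gives
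\[
\int_\Sigma e^f\Big(|\nabla^\Sigma\zeta|^2-\big(|B|^2+\Ric(\mathbf n,\mathbf n)-\nabla^2f(\mathbf n,\mathbf n)+\partial_{\mathbf n}h\big)\zeta^2\Big)\ge0
\]
for all smooth $\zeta$. We take $\zeta=e^{-f/2}$ and use
\begin{align*}
|B|^2+\Ric(\mathbf n,\mathbf n)&=\tfrac12R-K_\Sigma+\tfrac12|B|^2+\tfrac12H^2\ge\tfrac12R-K_\Sigma+\tfrac34H^2,\\
\nabla^2f(\mathbf n,\mathbf n)&=\tfrac32\,\Delta U/U-\tfrac23|\nabla^\Sigma f|^2-\tfrac23z^2-\Delta_\Sigma f-Hz .
\end{align*}
The total coefficient of $|\nabla^\Sigma f|^2$ is $\frac14-\frac23<0$, so this term can be dropped. With \eqref{eq:psc} we obtain
\[
\tfrac58|\Sigma|\le\int_\Sigma K_\Sigma+\int_\Sigma\Big(|\nabla h|-\tfrac34H^2-Hz-\tfrac23z^2\Big).
\]
Since $H=h-z$,
\[
\tfrac34H^2+Hz+\tfrac23z^2=\tfrac34h^2-\tfrac12hz+\tfrac5{12}z^2\ge\tfrac35h^2 .
\]
By \eqref{eq:h} and the Gauss--Bonnet theorem, $(\frac58-\varepsilon)|\Sigma|\le4\pi$.

Let $D$ be the component of $\overline\Omega$ containing $Q$, together with all bounded components of its complement. Then $D$ is compact and connected, and $M\setminus D$ is connected because $M$ has one end. If $\partial D$ had two components, some loop would cross one of them exactly once. This is impossible in a simply connected manifold. So $\partial D$ is a single component $\Sigma$ of $\partial\Omega$. Its $\tilde g$-area is the integral in the statement.
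\end{proof}

\begin{lemma}\label{lem:density}
For every ball $\mathbf B_s\subset\R^4$ of radius $s$,
\begin{equation}\label{eq:density}
\vol X^{-1}(\mathbf B_s)\le\frac85\cdot\frac{4\pi}3s^3 .
\end{equation}
Moreover $X$ is a proper embedding.
\end{lemma}

\begin{proof}
The set $X(M)$ has measure zero, so it suffices to consider balls centred at points $o\notin X(M)$. Consider the Lipschitz vector field
\[
Y=\frac{r\nabla r}{\max(r,s)^3}
\]
on $(M,g)$. It satisfies $|Y|\le r^{-2}$. Since $\Delta r^2=6$, we have $\diver Y=3s^{-3}$ on $\{r<s\}$ and $\diver Y=3r^{-3}(1-|\nabla r|^2)\ge0$ on $\{r>s\}$. For the domain $D$ of Lemma \ref{lem:bubble}, the divergence theorem gives
\[
3s^{-3}\vol\big(D\cap\{r<s\}\big)\le\int_{\partial D}r^{-2}\,d\sigma\le\frac{4\pi}{5/8-\varepsilon}.
\]
Let $Q$ exhaust $M$ and let $\varepsilon\to0$. This proves \eqref{eq:density}.

Every intrinsic unit ball of a complete minimal hypersurface has volume at least $4\pi/3$. A divergent sequence in $M$ with bounded image would thus give infinite volume in some $\mathbf B_s$. So $X$ is proper. At a point with two preimages the density would be at least $2$, contrary to \eqref{eq:density}. So $X$ is injective.
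\end{proof}

\begin{proposition}\label{prop:one}
If $M$ is simply connected and has one end, it is a hyperplane.
\end{proposition}

\begin{proof}
We identify $M$ with its image, which separates $\R^4$. We use the monotonicity formula, the compactness theorem for integral varifolds and Allard's regularity theorem; see \cite{Simon}.

Call a cone \emph{admissible} if it is a varifold limit of translated and rescaled copies of $M$. Admissible cones are stationary and integral. By \eqref{eq:density} their density is at most $\frac85$ at every point. Their tangent cones are admissible, by a diagonal argument.

An admissible cone invariant under translations along a $2$-plane consists of $k$ half-hyperplanes, counted with multiplicity, and $k/2\le\frac85$. By stationarity it is either a hyperplane of multiplicity one, or three half-hyperplanes meeting at $120^\circ$. In the second case, Allard's theorem gives smooth convergence with multiplicity one away from the axis. A circle linking the axis would then cross a copy of $M$ transversally exactly three times. This is impossible, since $M$ separates $\R^4$.

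Now consider an admissible cone of the form $\R\times\mathbf C'$. By the previous step and Allard's theorem, the link of $\mathbf C'$ is a disjoint union of great circles of $S^2$ with multiplicity one. Any two great circles intersect, so the cone is a hyperplane of multiplicity one.

Finally, let $\mathbf C$ be a tangent cone of $M$ at infinity. Its tangent cones at non-zero points split off a line, so they are hyperplanes of multiplicity one. Hence the link of $\mathbf C$ is a smooth embedded minimal surface in $S^3$, and the rescalings of $M$ converge to $\mathbf C$ smoothly with multiplicity one away from the origin. So \eqref{eq:stable} with $\delta=\frac13$ holds on $\mathbf C\setminus\{0\}$.

Let $\Gamma$ be a component of the link, with second fundamental form $A_\Gamma$ in $S^3$. Radial test functions on the cone over $\Gamma$ give
\[
\frac13\int_\Gamma|A_\Gamma|^2\le|\Gamma|\,\inf_{\eta\in C_c^\infty(0,\infty)}\frac{\int\eta'(t)^2t^2\,dt}{\int\eta(t)^2\,dt}=\frac14|\Gamma| .
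\]
By the Gauss equation, $2\pi\chi(\Gamma)=|\Gamma|-\frac12\int_\Gamma|A_\Gamma|^2\ge\frac58|\Gamma|>0$. Thus $\Gamma$ is a minimal $2$-sphere in $S^3$, hence an equator by Almgren's theorem \cite{Almgren}. Two equators intersect, so $\mathbf C$ is a hyperplane of multiplicity one. The density of $M$ at infinity is therefore $1$, and $M$ is a hyperplane by the monotonicity formula.
\end{proof}

\section{The harmonic case}

Let $u$ be harmonic on $\R^3$, and suppose that $A=D^2u$ satisfies \eqref{eq:lor}. We need two more differential relations. The superharmonicity contained in \eqref{eq:logdet} is due to Gleason and Wolff \cite{GW}.

\begin{lemma}\label{lem:F}
The function $F=\log\mu-3\log\lambda_1$ is subharmonic. Moreover, in an eigenbasis at any point,
\begin{equation}\label{eq:logdet}
\Delta\log|K|=-\sum_{k=1}^3\Big(\partial_k\log|K|-\frac{2T_{kkk}}{\lambda_k}\Big)^2 .
\end{equation}
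\end{lemma}

\begin{proof}
On $M_0$ we have $\partial_3\mu=\partial_3\lambda_1+T_{322}$ and $\lambda_1+(\mu+\lambda_2)=2\mu$. By Cauchy--Schwarz,
\[
\frac{(\partial_3\mu)^2}{\mu}\le\frac{2(\partial_3\lambda_1)^2}{\lambda_1}+\frac{2T_{322}^2}{\mu+\lambda_2}.
\]
Insert this in \eqref{eq:muexact}, and use $\mu+\lambda_j\le2\mu$ and $2\lambda_1\le\mu$. We get
\[
\Delta\log\mu\ge-\frac{2(\partial_3\lambda_1)^2}{\lambda_1\mu}\ge-|\nabla\log\lambda_1|^2 .
\]
By \eqref{eq:lam}, $\Delta\log\lambda_1\le-\frac13|\nabla\log\lambda_1|^2$. So $\Delta F\ge0$ almost everywhere. Since $F$ is locally semiconvex, it is subharmonic.

As $\Delta A=0$, we have $-\Delta\log|K|=\sum_{i,j,k}T_{ijk}^2/(\lambda_i\lambda_j)$. The coefficient of $T_{123}^2$ is $2(\lambda_1+\lambda_2+\lambda_3)/K=0$. Fix $k$, let $i,j$ be the other two indices, and put
\[
\alpha=\frac{T_{iik}}{\lambda_i},\qquad\beta=\frac{T_{jjk}}{\lambda_j},\qquad\gamma=\frac{T_{kkk}}{\lambda_k},\qquad s=-\frac{\lambda_i}{\lambda_k}.
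\]
Since $A$ and $T$ are trace-free, $\gamma=s\alpha+(1-s)\beta$. The terms of the sum involving $\alpha,\beta,\gamma$ add up to
\[
\gamma^2+(1-2s)\alpha^2+(2s-1)\beta^2=\big((1-s)\alpha+s\beta\big)^2=(\alpha+\beta-\gamma)^2 .
\]
Since $\partial_k\log|K|=\alpha+\beta+\gamma$, this is \eqref{eq:logdet}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harm}]
By Lemma \ref{lem:sign} and Proposition \ref{prop:local}, we may assume \eqref{eq:lor}. Below $R\ge2$, balls $B_R$ are centred at the origin, and $C$ is independent of $R$.

\emph{Step 1: $u$ is a polynomial.} The function $\varphi=\lambda_1^{1/3}$ is positive and superharmonic on $\R^3$. Comparison with $1/|x|$ gives $\varphi\ge c/(1+|x|)$. Thus $\log\lambda_1\ge-C\log R$ on $B_{2R}$. We have
\[
|K|\ge2\lambda_1^3,\qquad |K|\ge\tfrac12\lambda_1\mu^2 .
\]
By the first inequality and \eqref{eq:logdet}, the function $v=\log|K|+C\log R$ is non-negative and superharmonic on $B_{2R}$ for a suitable $C$. By the second, $F\le\frac12v+C\log R$ there. For $x\in B_R$ the mean value inequalities give
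\[
F(x)\le\frac1{|B_R|}\int_{B_R(x)}F\le\frac{4}{|B_{2R}|}\int_{B_{2R}}v+C\log R\le4v(0)+C\log R\le C\log R .
\]
In other words, $\mu^{1/9}\le R^C\varphi$ on $B_R$.

Each $u_{ij}$ is harmonic, and $|u_{ij}|\le\mu$. The sub-mean value inequality for harmonic functions holds with every positive exponent \cite{FS}. Hence
\[
\sup_{B_{R/2}}|u_{ij}|^{1/9}\le\frac C{|B_R|}\int_{B_R}\mu^{1/9}\le\frac{R^C}{|B_R|}\int_{B_R}\varphi\le R^C\varphi(0).
\]
So $D^2u$ has polynomial growth, and $u$ is a polynomial.

\emph{Step 2: $K$ is constant.} Let $K_d\ne0$ be the homogeneous part of top degree $d$ of the polynomial $K$. For $\omega\in S^2$ with $K_d(\omega)\ne0$, factor $t\mapsto K(Rt\omega)$ into linear factors. Since $\int_0^1t^2\log|t-\xi|\,dt$ is bounded below uniformly in $\xi\in\mathbb C$,
\[
3\int_0^1t^2\log|K(Rt\omega)|\,dt\ge d\log R+\log|K_d(\omega)|-C .
\]
The function $\log|K_d|$ is integrable on $S^2$. So the mean of $\log|K|$ over $B_R$ is at least $d\log R-C$. By superharmonicity this mean is at most $\log|K(0)|$. Thus $d=0$.

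\emph{Step 3: $u$ is quadratic.} We use the notation of the proof of Lemma \ref{lem:F}. Since $K$ is constant, $\alpha+\beta+\gamma=0$, and $\alpha+\beta-\gamma=0$ by \eqref{eq:logdet}. Hence $\gamma=0$ and $\beta=-\alpha$. The relation $\gamma=s\alpha+(1-s)\beta$ becomes $(\lambda_i-\lambda_j)\alpha=0$. Therefore
\[
\partial_k|A|^2=2(\lambda_i^2-\lambda_j^2)\alpha=0 .
\]
So $|A|^2$ is constant, and $0=\Delta|A|^2=2|D^3u|^2$.
\end{proof}

\section{The spherical case}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Condition \eqref{eq:lor} holds by hypothesis or, for $n=3$, by Proposition \ref{prop:local}. As $M$ is closed, \eqref{eq:supersub} gives
\[
0\le\int_M\varphi\,(\Delta\psi+\theta V\psi)=\langle\Delta\varphi+\theta V\varphi,\psi\rangle\le0 .
\]
So $\varphi$ and $\psi$ are positive solutions of the same equation. Then $\diver(\varphi^2\nabla(\psi/\varphi))=0$, and $\mu/\lambda_1$ is constant. Moreover, equality holds throughout \eqref{eq:lam} and \eqref{eq:mu} on $M_0$.

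Suppose that $\mu/\lambda_1>n-1$. Then $\mu+\lambda_1>n\lambda_1$, so equality in \eqref{eq:lam} forces $\partial_n\lambda_1=0$, and hence $\partial_n\mu=0$. Since $\mu+\lambda_j<n\mu$, equality in \eqref{eq:mu} forces $\partial_j\mu=0$ for $j<n$. So $\mu$ is constant, and $\Delta\mu+V\mu=0$ by equality in \eqref{eq:mu}.

By \eqref{eq:muexact}, $T_{njk}=0$ for all $j<n$ and all $k$. This says that $e_n$ is parallel. Every plane containing $e_n$ therefore has zero sectional curvature, and the Gauss equation gives $1-\mu\lambda_j=0$ for all $j<n$. Thus $\mu=(n-1)\lambda_1$, a contradiction.

We conclude that $\mu=(n-1)\lambda_1$, that is, $\lambda_1=\dots=\lambda_{n-1}$. By Theorem \ref{thm:rot}, $M$ is a hypersurface of revolution. The only closed embedded minimal hypersurfaces of revolution in $S^{n+1}$ are the equator and the stated Clifford hypersurface \cite{Otsuki,BL}.
\end{proof}

\section{Proof of the main theorems}

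\begin{proof}[Proof of Theorem \ref{thm:stable}]
Let $w$ be given by Lemma \ref{lem:FCS}. Lift $X$ and $w$ to the universal cover $\widetilde M$, which is complete and non-compact. If $\widetilde M$ has at least two ends, it is a catenoid by Proposition \ref{prop:two}. If it has one end, it is a hyperplane by Proposition \ref{prop:one}. In both cases the lifted immersion is injective, so $M=\widetilde M$.

It remains to see that the catenoid is not $\delta$-stable for $\delta>\frac13$. On it, $\psi=\mu^{1/3}$ solves \eqref{eq:w} and $\psi=O(|X|^{-1})$; see \cite{TZ}. Let $\eta$ be a standard cut-off function equal to $1$ for $|X|\le R$ and to $0$ for $|X|\ge2R$. Then
\[
\int|\nabla(\psi\eta)|^2-\frac13\int|A|^2\psi^2\eta^2=\int\psi^2|\nabla\eta|^2=O(R^{-1}).
\]
So \eqref{eq:stable} fails for $\delta>\frac13$ when $R$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The Jacobian of the Gauss map is $K$ up to a fixed sign. Hence (a) implies (b), by Lemma \ref{lem:sign}. On the catenoid $K=-2\lambda^3\ne0$, so (c) implies (a).

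Assume (b). By Proposition \ref{prop:local} we may choose the normal so that \eqref{eq:lor} holds. By Proposition \ref{prop:key}, $\varphi=\lambda_1^{1/3}$ is a positive, locally Lipschitz function with $\Delta\varphi+\frac13|A|^2\varphi\le0$. Testing this inequality with $\eta^2/\varphi$ gives
\[
\frac13\int_M|A|^2\eta^2\le\int_M\big(2\eta\langle\nabla\eta,\nabla\log\varphi\rangle-\eta^2|\nabla\log\varphi|^2\big)\le\int_M|\nabla\eta|^2 .
\]
Thus $M$ is $\frac13$-stable. It is not a hyperplane, because $K\not\equiv0$. By Theorem \ref{thm:stable} it is a catenoid, which is (c).
\end{proof}

\end{document}
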